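\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb}
\newcommand{\tpoint}[1]{\vspace{3mm}\par\noindent\refstepcounter{subsection}{\bf\thesubsection.} {\em #1. ---} }
\newcommand{\bpoint}[1]{\vspace{3mm}\par\noindent\refstepcounter{subsection}{\bf\thesubsection.} {\bf #1.} }
\newcommand{\bpf}{\par\noindent{\em Proof. }}
\newcommand{\epf}{\qed\vspace{8pt}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\PGL}{\operatorname{PGL}}

\begin{document}
\pagestyle{plain}
\title{Murphy's Law without smooth parameters:\\ canonical surfaces with linear syzygies}
\author{Claude}
\date{Autonomous unpublished manuscript}

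\begin{abstract}
Vakil proved that every singularity of finite type over $\Z$ appears, up to smooth parameters, on the moduli space of surfaces with very ample canonical bundle. He asked whether the smooth parameters can be removed, and conjectured that the canonical embedding can be required to satisfy property $N_p$ for any given $p$.

We prove both statements at once, in every characteristic: each scheme of finite type over $\Z$ is \'etale locally isomorphic to the moduli space of smooth surfaces whose canonical embedding satisfies $N_p$. The case $p=1$ answers a question of Catanese. The surfaces are abelian covers of the plane, branched over line arrangements whose unwanted moduli have been removed using roots of unity.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Say that a moduli space or stack $\mathcal N$ satisfies Murphy's Law {\em exactly} if for every scheme $Z$ of finite type over $\Z$ there are a scheme $U$, a surjective \'etale morphism $U\to Z$, and an \'etale morphism $U\to\mathcal N$. Murphy's Law in the sense of \cite{vakil} compares singularities by smooth morphisms instead.

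An ample line bundle $L$ satisfies {\em property $N_p$} if its section ring is generated in degree $1$, and the minimal free resolution of this ring over $\operatorname{Sym}H^0(L)$ is linear for $p$ steps. Such an $L$ is very ample, and $N_1$ says that the embedding is projectively normal with ideal generated by quadrics. Let $\cm_p$ be the stack of smooth connected projective surfaces $X$ without nonzero vector fields, such that $K_X$ is ample and satisfies $N_p$, and $H^1(X,jK_X)=0$ for all $j\geq0$.

\tpoint{Main Theorem}\label{main}
{\em For every $p\geq1$, the following satisfy Murphy's Law exactly.
\begin{enumerate}
\item[{\bf E1.}] the versal deformation spaces of smooth surfaces whose canonical bundle is very ample and satisfies $N_p$
\item[{\bf E2.}] the moduli stack $\cm_p$
\item[{\bf E3.}] the coarse moduli space of $\cm_p$
\item[{\bf E4.}] the versal deformation spaces of isolated normal Cohen--Macaulay threefold singularities
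\end{enumerate}}

For versal deformation spaces the statement means the following. Let $k$ be an algebraically closed field. Put $W=k$ in characteristic $0$, and let $W$ be the ring of Witt vectors of $k$ otherwise. Then for every $z\in Z(k)$ there is an object over $k$ whose minimal versal deformation ring over $W$ is isomorphic to $\widehat\oh_{Z_W,z}$.

The conditions defining $\cm_p$ are open, by semicontinuity of cohomology and of graded Betti numbers in flat families. So $\cm_p$ is open in the Deligne--Mumford stack of canonically polarized surfaces without vector fields. This stack is locally of finite type over $\Z$ and has a coarse moduli space (see \cite[Section~1]{vakil} and \cite[Theorem~1.8]{kollar}).

Theorem~\ref{main} strengthens parts {\bf M2a--c} and {\bf M7} of the Main Theorem of \cite{vakil}. It will be deduced from the following statement at closed points.

\tpoint{Theorem}\label{key}
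{\em Let $k$ be the algebraic closure of a finite field, $Z$ a scheme of finite type over $\Z$, $z\in Z(k)$, and $p\geq1$. There is a surface $X\in\cm_p(k)$ whose universal deformation ring is $\widehat\oh_{Z_W,z}$, and $\Aut(X)$ acts trivially on this ring.}

\bpoint{Philosophy}
Good syzygies place no restriction on deformations. For example, for any prime $\ell$ there is a surface in characteristic $\ell$, canonically embedded with linear syzygies for a hundred steps, whose deformation ring is exactly $W/\ell^7$. Taking $Z=\Spec\Z$ gives infinitesimally rigid surfaces with $N_p$ in every characteristic. The surface must be allowed to depend on $p$: its canonical ring is Gorenstein of regularity $3$, so the resolution is never linear to the end.

The two requirements work against each other. A cover has good syzygies when its branch divisor is very positive, and the usual way to arrange this is to add general ample curves, which move. We use only lines that are determined by their incidences, but make every blown-up point lie on very many of them. The main difficulty is to avoid unintended triple points, although no coordinate can be chosen freely.

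\bpoint{Notation}
$\Def$ denotes the deformation functor on Artin local $W$-algebras with residue field $k$. In Sections~\ref{arr}--\ref{syz} the data of Theorem~\ref{key} are fixed, and $q\in\{2,3\}$ is different from the characteristic of $k$. We often write line bundles additively.

\section{History, and further questions}

\bpoint{Smooth parameters}
The route from Mn\"ev's theorem to surfaces, through abelian covers of a blown-up plane, is Vakil's \cite{vakil}. It rests on the work of Pardini, Fantechi--Pardini and Manetti on abelian covers \cite{pardini,fp,manetti}. In his list of further questions Vakil asks whether ``smooth'' can be replaced by ``\'etale'', and notes that it cannot for Hilbert schemes.

Kapovich and Millson \cite{km} proved a version of Mn\"ev's theorem without extra parameters, but their points and lines may coincide, which prevents its use here. Covers branched over line arrangements go back to Hirzebruch \cite{hirz}, and their rigidity was studied by Bauer and Catanese \cite{bc}. Bauer and Pignatelli \cite{bp} found the first surfaces whose Kuranishi space is a nonreduced point.

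The closest earlier result that we know is due to B\"ohning, von Bothmer and Pignatelli \cite{bbp}. They realize $\Spec\mathbb C[x]/(x^2)$ exactly, on a surface with ample canonical bundle. Like them, we branch over all the lines and all the exceptional curves, and our proof of Theorem~\ref{defthm} follows their scheme.

\bpoint{Syzygies}
The same list in \cite{vakil} contains Catanese's question whether Murphy's Law survives when the canonical embedding is cut out by quadrics, and Vakil's conjecture that it survives under $N_p$. The general theorems on $N_p$, such as \cite{el}, concern sufficiently positive adjoint bundles, and do not apply to $K_X$ itself. We use Green's Koszul cohomology \cite{green} and kernel bundles. The idea of studying a canonical ring through the algebra structure of a cover appears in the work of Gallego and Purnaprajna \cite{gp}. Lemma~\ref{kernel} uses a regularity argument in the style of Arapura \cite{arapura}.

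\bpoint{Further questions}
We do not treat canonically polarized varieties of dimension greater than $2$, and we do not prove that our canonical rings are Koszul. Nor do we settle Vakil's question about the Hilbert scheme of curves in $\proj^3$.

\section{The starting point: pinning down Mn\"ev's configuration}\label{arr}

An {\em incidence scheme} parametrizes labeled sets of distinct points and distinct lines in $\proj^2$, with prescribed incidences and non-incidences. The first four points are the standard frame, any two of the lines meet in one of the points, and each line contains at least three of the points. We use the scheme-theoretic form of Mn\"ev's theorem \cite{mnev,lafforgue} proved by Lee and Vakil \cite[main theorem and Section~2.1]{lv}.

\tpoint{Theorem (Mn\"ev, Lafforgue, Lee--Vakil)}
{\em There are an open subscheme $I$ of an incidence scheme and a smooth morphism $I\to Z$ whose image contains the image of $z$.}

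\bpoint{The core}
View $\PGL_3\times I$ as a scheme of configurations with no normalization of the frame, and call their points and lines {\em core} points and lines. Let $F$ be a component of the fibre of $\PGL_3\times I\to Z$ over $z$. It is a smooth $\PGL_3$-stable variety, say of dimension $\rho$.

The core lines are determined by the core points. So the cotangent space at any point of $F$ has a basis of covectors, each pulled back from a single core point. Such a covector is conormal to a line. Hence there are labels $c_1,\dots,c_\rho$ of core points, with repetitions allowed, such that for all lines $(\al_1,\dots,\al_\rho)$ in a dense open subset of $(\proj^{2\vee})^\rho$, the conditions $c_i\in\al_i$ have a transverse solution in $F$.

\bpoint{Roots of unity}\label{roots}
Choose an integer $h$, large in terms of $I$ and $p$, and put $N=4\rho+8h$. Choose distinct odd primes $r_1,\dots,r_N$ different from the characteristic. Let $k_0\subset k$ be a finite field over which $F$ is defined and which contains the $r_a$-th roots of unity for all $a$.

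Finally let $e\gg0$, put $n_a=r_a^e$, and let $\zeta_a\in k$ have order $n_a$. Throughout, $O(1)$ denotes a quantity that is bounded as $e\to\infty$ with $h$ fixed.

The degree $d_a=[k_0(\zeta_a):k_0]$ is a power of $r_a$ and tends to infinity with $e$. Thus for any set $J$ of indices, the conjugates of $(\zeta_a)_{a\notin J}$ over $k_0(\zeta_a:a\in J)$ form a product of sets of sizes $d_a$. Such a product lies on no hypersurface of degree less than $\min d_a$.

\bpoint{Toric lines, pins and hubs}
Use affine coordinates $(x,y)$, and put $\Xi=\bigcup_a\mu_{n_a}$. The {\em toric lines} are the lines $x=\xi$ and $y=\xi$ for $\xi\in\Xi$, the {\em diagonals} $y=x$ and $y=\zeta_ax$, and the two axes. A {\em toric point} is a point on two toric lines.

The $n_a$ are pairwise coprime. So the only points on three toric lines are the points $e_1,e_2$ at infinity on the axes, the origin $e_3$, and the {\em chain points}
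$$(\xi,\xi)\quad(\xi\in\Xi),\qquad(\xi,\zeta_a\xi)\quad(\xi\in\mu_{n_a}).$$

For $1\leq i\leq N/4$, the {\em pin} $\al_i$ is the line through the two {\em base points} $(\zeta_{4i-3},\zeta_{4i-2})$ and $(\zeta_{4i-1},\zeta_{4i})$. The first $\rho$ are {\em core pins}. The others are {\em hub pins}, and they define the {\em hubs}
$$Q_j=\al_{\rho+2j-1}\cap\al_{\rho+2j}\qquad(1\leq j\leq h).$$
By \ref{roots}, for $e\gg0$ the conditions $c_i\in\al_i$ $(i\leq\rho)$ have a transverse solution in $F$. Fix one. From now on it is the core.

\tpoint{Lemma}\label{core}
{\em For $e\gg0$ the following hold.
\begin{enumerate}
\item[(a)] No core point is on a toric line, and no toric point is on a core line.
\item[(b)] A core pin $\al_i$ contains no core point other than $c_i$. If it passes through the intersection of a core line with a toric line or another core pin, then that intersection is $c_i$.
\end{enumerate}}

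\bpf
A toric line is rational over a field generated over $k_0$ by one $\zeta_a$, and a toric point over a field generated by two. Fix a possible failure of (a) or (b), and let $J$ be the set of indices of the toric line or point involved. Then $|J|\leq2$ in (a) and $|J|\leq1$ in (b).

Replace the $\zeta_a$ with $a\leq4\rho$ and $a\notin J$ by variables, keeping all $4\rho$ coordinates distinct. Let $T$ be the resulting parameter space of core pins, and put $\tau=\dim T$. Let $\mathcal P\subset F\times T$ be given by $c_i\in\al_i$ for all $i$.

For a fixed point of $F$, these conditions involve disjoint sets of variables. Each is nontrivial, unless $J$ freezes a base point of $\al_i$ and $c_i$ equals that point. Since $F$ is $\PGL_3$-stable, the exception occurs in codimension $2$ on $F$. So the fibres of $\mathcal P\to F$ have dimension at most $\tau-\rho$, except over a set of codimension $2$, where they have dimension at most $\tau-\rho+1$.

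The failure in (a) defines a proper closed subset of $F$, again by $\PGL_3$-stability. It therefore defines a subset of $\mathcal P$ of dimension less than $\tau$.

In (b), the failure forces $\al_i$ to be the line joining $c_i$ to a second point, which is determined by the core, the other pins and the given toric line. This imposes two conditions on the variables of $\al_i$, since at most one of its coordinates is frozen. Again we get a subset of dimension less than $\tau$. (The lines in the second sentence of (b) are distinct, by (a) and the first sentence of (b).)

The images of these subsets in $T$ belong to finitely many constructible families independent of $e$. The parameters of the families are the frozen coordinates and the given point or line. So each image lies on a hypersurface of degree $O(1)$. It is also stable under the Galois group of $k$ over $k_0(\zeta_a:a\in J)$. By \ref{roots} it does not contain our tuple of roots of unity.
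\epf

\bpoint{The arrangement}\label{defarr}
The {\em marked points} are $e_1,e_2,e_3$, the chain points, the base points, the core points, the hubs, and some of the two toric points $(\zeta_1^{-1},\zeta_2^{\pm1})$. A marked point is {\em ordinary} if it is not a hub.

For each ordinary point $P$ choose a set $\Theta_P$ of hubs with $1\leq|\Theta_P|\leq q$. If $P$ is a base point of a hub pin, require $\Theta_P$ to contain the hub of that pin. The {\em spokes} are the lines $PQ$, where $Q$ is a hub not in $\Theta_P$.

The {\em arrangement} consists of the toric lines (possibly omitting one or both axes), the core lines, the pins and the spokes. The remaining choices will be made in Lemma~\ref{cong}.

\tpoint{Proposition}\label{general}
{\em For $e\gg0$, the points and lines listed above are distinct. The only marked points on a pin are its base points and its $c_i$ or hub. No hub is on a toric or core line. A spoke contains exactly two marked points. Every point on three lines of the arrangement is marked. No three hubs are collinear.}

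\bpf
For each $a$ choose $\gamma_a\in\operatorname{Gal}(k/k_0)$ moving $\zeta_a$ and fixing all other $\zeta_b$. The core has degree $O(1)$ over $k_0(\zeta_1,\dots,\zeta_{4\rho})$, so for $a>4\rho$ we may also require $\gamma_a$ to fix the core.

Each object has a set of indices, and is fixed by $\gamma_a$ for all other $a$. A toric line has at most one index, a toric point at most two, a pin four, and a hub eight. Core points and lines have the indices $1,\dots,4\rho$. A spoke has the indices of its two marked points.

If $a$ is an index of a pin $\al$, then $\gamma_a\al$ is a different line through one of the base points of $\al$. Hence:
\begin{equation}\label{star}
\text{a point of $\al$ fixed by $\gamma_a$, for an index $a$ of $\al$, is a base point.}
\end{equation}
So pins differ from each other and from toric lines. A pin contains no toric point except its base points, and no hub defined by other pins. A hub pin contains no core point.

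Consider three lines that are not spokes. If one is a hub pin, or if one is a core pin and none is a core line, then \eqref{star} shows that a common point is a base point of that pin. In particular a hub lies on no third such line. Three toric lines, or two core lines, can meet only in a marked point. The remaining triples are covered by Lemma~\ref{core}. Together with that lemma, this proves the assertions about the lines that are not spokes, and shows that the marked points are distinct.

Now let $PQ$ be a spoke, with $Q=\al\cap\al'$. Let $a$ be an index of $Q$ that is not an index of $P$, say an index of $\al$. By \eqref{star}, $\gamma_aQ$ is a point of $\al'$ different from $Q$. As $P\notin\al'$, the line $\gamma_a(PQ)$ differs from $PQ$. So $P$ is the only point of $PQ$ that $\gamma_a$ can fix.

A marked point other than $Q$ shares at most two indices with $Q$. Choosing $a$ to avoid these and those of $P$, we see that $PQ$ contains no third marked point. It follows that $PQ$ differs from all the other lines.

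A line of the arrangement that misses $Q$ also shares at most two indices with $Q$. Two such lines and $P$ therefore use at most six of the eight indices of $Q$. So the two lines can meet on $PQ$ only at $P$.

Finally, the line through two other hubs is fixed by $\gamma_a$ for every index $a$ of $\al$. If it contained $Q$, it would contain $\gamma_aQ$ and equal $\al'$, which is impossible.
\epf

\tpoint{Proposition}\label{inc}
{\em Consider the functor of liftings of the marked points and the lines which preserve all incidences and fix the frame $e_1,e_2,e_3,(1,1)$. It is prorepresented by $\widehat\oh_{Z_W,z}$.}

\bpf
In such a lifting, the toric lines other than the axes have the form $x=x_\xi$, $y=y_\xi$, $y=x$ and $y=\theta_ax$, with $x_1=1$. The chain points give $y_\xi=x_\xi$, and $x_{\zeta_a\xi}=\theta_ax_\xi$ for $\xi\in\mu_{n_a}$. Thus $\theta_a^{n_a}=1$. Since $n_a$ is invertible, $\theta_a$ and all the $x_\xi$ are Teichm\"uller lifts. Conversely, these lifts satisfy all the toric incidences.

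So the toric points, the pins and the hubs lift uniquely. By Proposition~\ref{general}, each spoke is determined by its two marked points and imposes no condition.

What remains is a lifting of the core with $c_i$ on the lift of $\al_i$ for $i\leq\rho$. These $\rho$ equations on $(\PGL_3\times I)_W$ cut the fibre $F$ transversally. They therefore define a scheme \'etale over $Z_W$ at our point.
\epf

\tpoint{Lemma}\label{cong}
{\em The choices in \ref{defarr} can be made so that the number of lines is divisible by $q$, and the number of lines through each marked point is $1$ modulo $q$. We may also arrange that there are $2h$ distinct chain points $P_i,P_i'$ $(1\leq i\leq h)$ with $\Theta_{P_i}\cap\Theta_{P_i'}=\emptyset$.}

\bpf
All congruences are modulo $q$. Choose which axes to include so that the number of lines other than spokes is congruent to $h$.

Let $b_P$ be the number of those lines through $P$. Marking one of the points $(\zeta_1^{-1},\zeta_2^{\pm1})$ lowers $\sum_{P\text{ ordinary}}(1-b_P)$ by one, so we can make this sum congruent to $-h$.

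Choose $|\Theta_P|\equiv b_P+h-1$. Then every ordinary point has the required multiplicity. The number of spokes is congruent to $-h$, so the total number of lines is divisible by $q$.

There are arbitrarily many chain points. Reserve $2h$ of them for the last assertion. For each $j<h$, reserve $q-1$ more, with $\Theta_P$ containing $Q_h$ but not $Q_j$. Replacing $Q_h$ by $Q_j$ in a suitable number of these sets gives $Q_j$ the required multiplicity. The multiplicities of all the hubs have sum congruent to $2h-h=h$, so that of $Q_h$ is then correct too.
\epf

\section{Abelian covers: deformations and automorphisms}\label{covers}

Let $\beta:S\to\proj^2$ be the blow-up of the marked points, $H$ the class of a line, and $E_P$ the exceptional curves. Let $D$ be the union of all the $E_P$ and the strict transforms of all the lines. By Proposition~\ref{general} it has simple normal crossings.

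\bpoint{Types of lines}
Give the points $P_i,P_i'$ of Lemma~\ref{cong} class $i$, and all other ordinary points class $1$. A spoke $PQ_j$ with $P$ of class $i$ has {\em type} $(i,j)$. All $h^2$ such types occur. The lines $x=\xi$ form one further type, the lines $y=\xi$ another, and every remaining line is alone in its type. Lines of the same type have disjoint strict transforms.

Let $G=\F_q^{r+1}$, where $h^7\leq q^r<3h^7$. Fix a nonzero $\chi_0\in G^\vee$, and let $G_0=\{\si\in G:\chi_0(\si)=-1\}$.

\tpoint{Lemma}\label{colors}
{\em If $h$ is large enough, independently of $e$, one can give each line $\ell$ a color $\si_\ell\in G_0$, depending only on its type, so that the following hold.
\begin{enumerate}
\item[(a)] $\sum_\ell\si_\ell=0$, and $\si_P:=\sum_{\ell\ni P}\si_\ell$ is in $G_0$ for each marked $P$.
\item[(b)] Different types have different colors, and $\si_P\neq\si_\ell$ if $P\in\ell$.
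\item[(c)] Each nonzero $\chi\in G^\vee$ is nonzero on at least $h/4$ entries of each row and each column of the array $(\si_{(i,j)})$.
\end{enumerate}}

\bpf
Let $\Delta$ be the line $y=x$. Color all the other types independently and uniformly at random from $G_0$, and define $\si_\Delta$ by $\sum\si_\ell=0$. Lemma~\ref{cong} gives $\si_\Delta\in G_0$ and (a).

Each difference in (b) is a nontrivial $\F_q$-linear combination of the independent colors. This is clear for two types other than $\Delta$. For $\si_\Delta-\si_\ell$, and for $\si_P-\si_\ell$ with $P\in\Delta\neq\ell$, a pin other than $\ell$ has coefficient $-1$. In the remaining cases, a spoke through $P$ (or a pin, if $P$ is a hub) other than $\ell$ has coefficient $1$. So each difference vanishes with probability at most $q^{-r}$.

There are $O(h^2)$ types. For a chain point, the expression for $\si_P$ is determined by its class, its diagonal and $\Theta_P$, giving $O(h^5)$ possibilities. There are $O(h)$ other marked points, and $O(h)$ types occur at each marked point. So (b) consists of $O(h^6)$ conditions, with constants depending only on $I$. It fails with probability $O(1/h)$.

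Condition (c) is automatic for multiples of $\chi_0$. Any other $\chi$ is nonzero on each entry with probability at least $1/2$. By Hoeffding's inequality, (c) fails with probability at most $2h|G|\exp(-h/8)$. Both probabilities tend to $0$.
\epf

\bpoint{The cover}\label{cover}
Give $E_P$ the color $\si_P$. Let $\langle\si,\chi\rangle\in\{0,\dots,q-1\}$ represent $\chi(\si)$. For $\chi\in G^\vee$ put $a_\ell=\langle\si_\ell,\chi\rangle/q$, and
$$L_\chi=w_\chi H-\sum_Pm_PE_P,\qquad w_\chi=\sum_\ell a_\ell,\qquad m_P=\Big\lfloor\sum_{\ell\ni P}a_\ell\Big\rfloor.$$
By Lemma~\ref{colors}(a), $w_\chi$ is an integer and $qL_\chi=\sum\langle\si_i,\chi\rangle D_i$, where $D_i$ runs over the components of $D$ and $\si_i$ is the color of $D_i$. Components that meet have different colors in $G_0$, and such colors are linearly independent.

By \cite[Theorem~2.1, Propositions~3.1 and~4.1]{pardini} there is a smooth $G$-cover $\pi:X\to S$ branched over $D$, with the following properties. It is locally given by extracting $q$-th roots of the equations of the $D_i$, and these properties require only that $q$ be invertible.
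\begin{enumerate}
\item[(i)] $\pi_*\oh_X=\bigoplus_\chi L_\chi^{-1}$. The multiplication $L_\chi^{-1}\otimes L_\psi^{-1}\to L_{\chi+\psi}^{-1}$ vanishes exactly along those $D_i$ with $\langle\si_i,\chi\rangle+\langle\si_i,\psi\rangle\geq q$.
\item[(ii)] $\pi_*T_X=\bigoplus_\chi T_S(-\log D_\chi)\otimes L_\chi^{-1}$, where $D_\chi$ is the union of the $D_i$ with $\langle\si_i,\chi\rangle\neq q-1$.
\end{enumerate}
As $w_\chi>0$ for $\chi\neq0$, the surface $X$ is connected. Put $B_\chi=K_S+L_\chi$ and $L=B_{\chi_0}$. Every color has $\langle\si_i,\chi_0\rangle=q-1$, so the ramification formula gives
$$K_X=\pi^*L.$$

\bpoint{Good classes}
Order the marked points so that the ordinary points which are not chain points come first, then the chain points, then the hubs.

Call a class $dH-\sum t_PE_P$ {\em good} if all $t_P\geq0$, and for each $P$ there is a form of degree at most $d-t_P$ which is nonzero at $P$ and vanishes to order at least $t_{P'}$ at each $P'<P$. Sums of good classes are good, and $0$ and $H$ are good.

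If $B$ is good then $H^1(B)=H^2(B)=0$. Indeed $d\geq0$, and the given forms show, one point at a time, that forms of degree $d$ surject onto $\bigoplus_P\oh_P/\mathfrak m_P^{t_P}$.

Let $s$ be the number of marked points. The class
$$A=H+\sum_P(H-E_P)=(s+1)H-\sum_PE_P$$
is good, and is very ample because it comes from the embedding $S\subset\proj^2\times(\proj^1)^s$. Put $C=2p+4$, and call $B$ {\em very good} if $B-CA$ is good. A very good class is $0$-regular with respect to $A$, and hence globally generated \cite[Lecture~14]{mumford}.

\tpoint{Proposition}\label{positive}
{\em If $h\geq12(2C+9)$ and $e\gg0$, then $B_\chi-sH$, and hence $B_\chi$, is very good for every $\chi\neq0$.}

\bpf
We have $s=2\sum n_a+O(1)$, and each diagonal contains at most $s/2+O(1)$ marked points. Each of $e_1,e_2$ is on $s/2+O(1)$ lines, each hub is on at most $s$ lines, and each chain point is on at most $h+3$. Every other marked point is on $O(1)$ lines.

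Write $w=w_\chi$ and $\nu=h/12-1\geq2C+8$. Let $j_P$ be the sum of the $a_\ell$ over the spokes through $P$. Lemma~\ref{colors}(c) gives $j_P\geq\nu$ for all $P$. Each spoke joins one ordinary point to one hub, so
$$\nu s-O(1)\leq\sum_{P\text{ ordinary}}j_P=\sum_{Q\text{ hub}}j_Q\leq w.$$

The class $B_\chi-sH-CA$ has degree $w-(C+1)s-O(1)$, and multiplicities $m_P-1-C$, which lie in $[0,m_P]$. Since $(\nu-5)/2>C+1$, it suffices to find for each $P$ a form $f$, nonzero at $P$ and of order at least $m_{P'}$ at each $P'<P$, with
\begin{equation}\label{cost}
\deg f+m_P\leq w-\tfrac12(\nu-5)s+O(1).
\end{equation}

The multiplicities in the first group of points have sum at most $s+O(1)$. We always handle these points one at a time, using lines that miss $P$. This settles the case where $P$ is in the first group.

Suppose $P$ is a chain point, on the diagonal $\Delta$. Use each other diagonal $h+3$ times, and handle the chain points of $\Delta$ one at a time. For those points $m_{P'}\leq j_{P'}+3$. At least $s/2-O(1)$ ordinary points lie off $\Delta$, so the sum of the $j_{P'}$ on $\Delta$ is at most $w-\nu s/2+O(1)$. Hence
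$$\deg f+m_P\leq s+(w-\tfrac12\nu s)+\tfrac32s+O(1),$$
which is \eqref{cost}.

Suppose $P$ is a hub. Use every diagonal $h+3$ times. List the other hubs by decreasing multiplicity, and join them in consecutive pairs. The joining lines miss $P$, by Proposition~\ref{general}. Take each with the larger of its two multiplicities, and handle a leftover hub by any line missing $P$. This costs at most $\frac12(\sum m_Q+\max m_Q)\leq\frac12(w+s)+O(1)$. So $\deg f+m_P\leq\frac12w+\frac52s+O(1)$. This implies \eqref{cost}, because $w\geq\nu s-O(1)$.
\epf

\tpoint{Theorem}\label{defthm}
{\em We have $H^0(T_X)=0$, and $\Def X$ is prorepresented by $\widehat\oh_{Z_W,z}$. The group $G$ acts trivially on $\Def X$.}

\bpf
We first identify $\Def(S,D)$ with the functor of Proposition~\ref{inc}. We have $R\beta_*T_S=\mathcal I\otimes T_{\proj^2}$, where $\mathcal I$ is the ideal of the marked points. Thus $H^0(T_S)=H^2(T_S)=0$, and $H^1(T_S)$ is the space of first-order motions of the marked points outside the frame. So every deformation of $S$ is, uniquely, the blow-up of $\proj^2$ along liftings of the marked points with the frame fixed.

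Each $E_P$ lifts uniquely, and so does each line bundle on $S$. A lifting of the strict transform of $\ell$ is therefore a divisor in the class $H-\sum_{P\in\ell}E_P$. This is the same thing as a lifting of $\ell$ containing the lifted points.

Next, let $\chi\neq0$. Use the sequences
$$0\to\oh_S(-3H)\to\oh_S(-2H)^3\to\beta^*\Omega_{\proj^2}\to0,$$
$$0\to\beta^*\Omega_{\proj^2}\to\Omega_S\to\textstyle\bigoplus_P\Omega_{E_P}\to0.$$
The classes $B_\chi-2H$ and $B_\chi-3H$ are good, and $B_\chi\cdot E_P\geq1$. So $\Omega_S\otimes B_\chi$ has no higher cohomology. By Serre duality, $H^0$ and $H^1$ of $T_S\otimes L_\chi^{-1}$ vanish.

Each $D_i$ is a smooth rational curve and $B_\chi$ is nef, so $(D_i-L_\chi)\cdot D_i=-2-B_\chi\cdot D_i<0$. The sequence
$$0\to T_S(-\log D_\chi)\to T_S\to\textstyle\bigoplus_{D_i\subset D_\chi}\oh_{D_i}(D_i)\to0$$
now shows that $H^0$ and $H^1$ of the $\chi$-summand in \ref{cover}(ii) vanish. Hence $H^0(T_X)=0$. Moreover the inclusion of the invariant summand $T_S(-\log D)$ in $\pi_*T_X$ is bijective on $H^1$ and injective on $H^2$.

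The surface $X$ is a finite \'etale $G$-cover of the stack obtained from $S$ by extracting $q$-th roots of the $D_i$. Such covers lift uniquely along nilpotent thickenings. This defines a morphism $\Def(S,D)\to\Def X$.

Local infinitesimal automorphisms of $(S,D)$ lift uniquely to $G$-equivariant ones of $X$. So the maps on tangent and obstruction spaces are those induced by the inclusion above. The morphism is therefore smooth, and bijective on tangent spaces. Both functors are prorepresentable, so it is an isomorphism. In particular the action of $G$ extends to every deformation of $X$, which gives the last assertion.
\epf

\tpoint{Proposition}\label{aut}
{\em For $e\gg0$, $\Aut(X)=G$.}

\bpf
Let $\varphi\in\Aut(X)$, $\eta=\pi^*H$ and $\eta'=\varphi^*\eta$. Since $L-sH$ and $\eta'$ are nef,
$$s\,\eta\cdot\eta'\leq K_X\cdot\eta'=K_X\cdot\eta=|G|(w_{\chi_0}-3).$$
There are at most $(h+1)s+O(1)$ lines, so $\eta\cdot\eta'=O(1)$. On the other hand $w_\chi\to\infty$ for $\chi\neq0$.

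Let $B$ be the norm of $\eta'$, a line bundle on $S$ with $B\cdot H=\eta\cdot\eta'$. Then $H^0(B-L_\chi)=0$ for $\chi\neq0$, so every section of $\pi^*B$ comes from $S$. Let $u$ and $v\neq0$ be sections of $\eta'$. Multiplying both by $\prod_{g\neq0}g^*v$ expresses $u/v$ as a ratio of sections of $\pi^*B$. Hence $u/v\in k(S)$.

Such ratios generate $\varphi^*k(S)$, so $\varphi^*k(S)=k(S)$ by degrees. Thus $\varphi$ normalizes $G$ and induces an automorphism of $(S,D)$. We show that the latter is trivial.

Each $E_P$ meets at most $s$ other components of $D$. The strict transform of a line meets those of all spokes sharing no marked point with it, and there are at least $(h-q-1)(s/2-O(1))>s$ of these. So the automorphism permutes the $E_P$, and comes from a projectivity preserving the arrangement.

The diagonals are the only lines whose number of marked points is unbounded in $e$, and these numbers are different for different diagonals. So the projectivity fixes every diagonal, and hence every line through $e_3$.

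The points $e_1,e_2$ are the only ones on an unbounded number of lines with three or more marked points. They lie on different lines through $e_3$, so each is fixed. The projectivity is therefore $(x,y)\mapsto(cx,cy)$ with $c\,\Xi=\Xi$. Then $c\in\mu_{n_a}$ for some $a$, and $c\zeta_b\in\Xi$ for $b\neq a$ forces $c=1$.
\epf

\section{Syzygies: the proof of Theorem~\ref{key}}\label{syz}

For a globally generated line bundle $B$ on $S$, let $M_B$ be the kernel of $H^0(B)\otimes\oh_S\to B$.

\tpoint{Lemma}\label{kernel}
{\em Let $B$ and $B'$ be very good, and let $0\leq i\leq p$. Then $H^1(\wedge^{i+1}M_L\otimes B)=0$, and the multiplication
$$H^0(B')\otimes H^0(\wedge^iM_L\otimes B)\to H^0(\wedge^iM_L\otimes B\otimes B')$$
is surjective.}

\bpf
Regularity is taken with respect to $A$. We use Mumford's theorem \cite[Lecture~14]{mumford}, and the vanishing of the higher cohomology of $jA$ for $j\geq0$.

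Say that a vector bundle has {\em level} $c$ if it is the cokernel of a map from a sum of copies of $\oh(-(c+2)A)$ to a sum of copies of $\oh(-cA)$. Since $B'$ is $0$-regular, $H^0(B')\otimes H^0(A)\to H^0(B'+A)$ is onto. It follows that $M_{B'}$ is $2$-regular. So $M_{B'}$ is a quotient of $H^0(M_{B'}(2A))\otimes\oh(-2A)$, and by the same argument the kernel is $4$-regular. Thus $M_{B'}$, and likewise $M_L$, has level $2$.

The usual presentations of exterior powers and tensor products of cokernels, valid in every characteristic, show that $\wedge^{i+1}M_L$ and $M_{B'}\otimes\wedge^iM_L$ have level $2i+2$.

If $\mathcal E$ has level $c$ and $B-(c+2)A$ is good, then $H^1(\mathcal E\otimes B)=0$. Indeed $H^1(B-cA)=0$ and $H^2(B-(c+2)A)=0$, and $H^2$ is right exact on a surface. As $2i+4\leq C$, this applies to both bundles and gives both assertions.
\epf

\tpoint{Theorem}\label{np}
{\em The bundle $K_X$ is ample and satisfies $N_p$, and $H^1(X,jK_X)=0$ for all $j\geq0$.}

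\bpf
Ampleness holds because $L$ is ample and $\pi$ is finite.

Write $\bar\chi=\chi_0-\chi$. Every color satisfies $\langle\si_i,\chi\rangle+\langle\si_i,\bar\chi\rangle=q-1$. By \ref{cover}(i), the multiplication $L_\chi^{-1}\otimes L_{\bar\chi}^{-1}\to L_{\chi_0}^{-1}$ is an isomorphism. So the canonical ring is $R=\bigoplus_\chi R^\chi$, where
$$R^\chi_j=H^0(jL-L_\chi)=H^0\big(B_{\bar\chi}+(j-1)L\big).$$

Here $B_0=K_S$, and all the other $B_\chi$ are very good. The class $K_S+L$ is also very good, since it equals $B_\chi+B_{\bar\chi}$ for any $\chi\neq0,\chi_0$. Thus for $j\geq1$ each summand of $\pi_*\oh_X(jK_X)$ is good or equal to $K_S$, and $H^1(jK_X)=0$. The case $j=0$ follows by duality.

Write $R_1=V\oplus V'$, with $V=R_1^0=H^0(L)$ and $V'=\bigoplus_{\chi\neq0,\chi_0}R_1^\chi$. Note that $R_1^{\chi_0}=H^0(K_S)=0$.

{\em Syzygies over $V$.} Let $T^\chi_{i,j}$ be the Koszul cohomology of $R^\chi$ over $\operatorname{Sym}V$ at the term $\wedge^iV\otimes R_j^\chi$. Then
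$$T^\chi_{i,j}=\operatorname{coker}\Big(\wedge^{i+1}V\otimes R^\chi_{j-1}\to H^0\big(\wedge^iM_L\otimes(B_{\bar\chi}+(j-1)L)\big)\Big).$$
This embeds in $H^1\big(\wedge^{i+1}M_L\otimes(B_{\bar\chi}+(j-2)L)\big)$. Let $i\leq p$. By Lemma~\ref{kernel},
\begin{equation}\label{strands}
T^\chi_{i,j}=0\quad\text{if $j\geq3$, or if $j=2$ and $\chi\neq\chi_0$.}
\end{equation}

For $\chi\neq0,\chi_0$ we have $R_0^{\bar\chi}=0$, so $T^{\bar\chi}_{i,1}=H^0(\wedge^iM_L\otimes B_\chi)$. Similarly $T^{\chi_0}_{i,2}=H^0(\wedge^iM_L\otimes(K_S+L))$. Since $R_1^\chi=H^0(B_{\bar\chi})$, Lemma~\ref{kernel} shows that
\begin{equation}\label{onto}
R_1^\chi\otimes T^{\bar\chi}_{i,1}\to T^{\chi_0}_{i,2}\quad\text{is surjective for every $\chi\neq0,\chi_0$.}
\end{equation}

{\em Syzygies over $V\oplus V'$.} Property $N_p$ is the vanishing of the Koszul groups $K_{n,j}(R;R_1)$ for $n\leq p$ and $j\geq2$. Put $T_{i,j}=\bigoplus_\chi T^\chi_{i,j}$. Taking cohomology first along $V$ gives a spectral sequence with terms $\wedge^aV'\otimes T_{i,j}$, contributing to $K_{a+i,j}(R;R_1)$. Its first differential is the Koszul map
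$$\delta:\wedge^{a+1}V'\otimes T_{i,j-1}\to\wedge^aV'\otimes T_{i,j}.$$
By \eqref{strands}, it is enough to show that $\delta$ is onto when $j=2$ and $a+i\leq p$.

Take $v_1,\dots,v_a\in V'$, with $v_b\in R_1^{\psi_b}$. As $|G|\geq p+3$, we can choose $\chi\notin\{0,\chi_0,\psi_1,\dots,\psi_a\}$. Let $v\in R_1^\chi$ and $t\in T^{\bar\chi}_{i,1}$. The product $v_bt$ lies in $T_{i,2}^{\bar\chi+\psi_b}$, which is zero by \eqref{strands} because $\psi_b\neq\chi$. Therefore
$$\delta(v\wedge v_1\wedge\dots\wedge v_a\otimes t)=\pm\,v_1\wedge\dots\wedge v_a\otimes vt.$$
By \eqref{strands} and \eqref{onto}, the products $vt$ span $T_{i,2}$. So $\delta$ is onto.
\epf

Theorems~\ref{defthm} and~\ref{np} and Proposition~\ref{aut} together prove Theorem~\ref{key}.

\section{From one surface to the rest of Theorem~\ref{main}}

\bpoint{Proof of E1--E3}
Take a closed point of $Z$, a geometric point $z$ over it, and the surface $X$ of Theorem~\ref{key}. Let $W^h$ be the strict henselization of $\Z$ at the residue characteristic. Over $W^h$, the scheme $Z$ at $z$ and an \'etale chart of $\cm_p$ at $[X]$ have isomorphic completed local rings. By Artin approximation \cite[Corollary~2.6]{artin} they have a common \'etale neighborhood.

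Since $W^h$ is a filtered colimit of \'etale $\Z$-algebras, we obtain a scheme $U_z$ that is \'etale over both $Z$ and $\cm_p$, with a point lying over $z$ and $[X]$.

The completed strict local ring of the coarse space at $[X]$ is the ring of $\Aut(X)$-invariants in the universal deformation ring. The action is trivial, so after shrinking, $U_z$ is \'etale over the coarse space as well.

Finitely many $U_z$ cover $Z$, and their disjoint union $U$ proves {\bf E2} and {\bf E3}. Any point of $Z$ with values in an algebraically closed field lifts to $U$, and the corresponding surface proves {\bf E1}.

\bpoint{Proof of E4}
We use Schlessinger's cone construction \cite{sch}, as in \cite{vakil}. Let $X$ be a surface just obtained. By duality $H^1(jK_X)=0$ for all $j\in\Z$. Choose $m>0$ such that $H^1(T_X(vmK_X))=0$ for all $v\neq0$, and put
$$Y=\Spec\bigoplus_{v\geq0}H^0(X,vmK_X).$$
This is a normal Cohen--Macaulay threefold, smooth away from its vertex. Let $Y^\circ$ be the complement of the vertex, a $\mathbb G_m$-torsor over $X$.

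We have $H^i(T_{Y^\circ})=\bigoplus_{v\in\Z}H^i(\mathcal E(vmK_X))$, where $\mathcal E$ is the Atiyah extension of $T_X$ by $\oh_X$ attached to $mK_X$. For $i=1$ only the term $v=0$ survives. The terms with $v=0$ are the tangent and obstruction spaces of $\Def(X,mK_X)$. This functor equals $\Def X$, because $mK_X$ lifts and $H^1(\oh_X)=0$. So $\Def X\to\Def Y^\circ$ is smooth, and bijective on tangent spaces.

The relative pluricanonical ring of a deformation of $X$ is flat, so this morphism factors through $\Def Y$. Also $\Def Y\to\Def Y^\circ$ is injective, since $Y$ has depth at least $2$ at the vertex. Hence $\Def Y=\Def Y^\circ$, and $\Def X$ is its hull. This proves {\bf E4}. \qed

\end{document}
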